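\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem*{example}{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\BB}{\mathbb B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\kg}{\mathfrak g}
\newcommand{\bm}{\mathbf m}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Sim}{Sim}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\inj}{inj}
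\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Leb}{Leb}

\title[Optimal Khintchine--Schmidt theorem for self-similar measures]{The Khintchine--Schmidt theorem for self-similar measures: optimal moment and optimal error term}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the theorems of Khintchine and Schmidt for every irreducible self-similar measure on $\R^d$ with finite Lyapunov exponent, and show that no weaker moment condition suffices. B\'enard, He and Zhang required a finite exponential moment and counted solutions without an error term.

We obtain the error $O(\Psi^{1/2}(\log\Psi)^{1/2+\eps})$, where $\Psi$ is the main term. More precisely, we give an integral test for the error. It is the same for all these measures, and it excludes $\eps=0$.

The proof disintegrates the measure and couples the associated diagonal trajectories with independent Haar random lattices.
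\end{abstract}
\maketitle

\section{Introduction}

Fix $d\ge1$. A similarity of $\R^d$ is a map $\phi(s)=r_\phi O_\phi s+b_\phi$ with $r_\phi>0$, $O_\phi\in O(d)$, $b_\phi\in\R^d$. A probability measure $\lambda$ on the group $\Sim(\R^d)$ of these maps is \emph{irreducible} if $\R^d$ is the only affine subspace preserved by $\lambda$-almost every $\phi$. A probability measure $\sigma$ on $\R^d$ is \emph{$\lambda$-stationary} if $\sigma=\int\phi_\star\sigma\,d\lambda(\phi)$, and it is then called \emph{self-similar}. Our only integrability assumption is
\begin{equation}\label{moment}
\int\log^+(1/r_\phi)\,d\lambda(\phi)<\infty .
\end{equation}
When $\lambda$ is irreducible and $\sigma$ exists, this just says that the Lyapunov exponent $-\int\log r_\phi\,d\lambda$ is finite (Lemma \ref{logmoment}).

\begin{example}
All finite irreducible contracting systems are covered, with or without overlaps. So is the measure on the middle-thirds Cantor set for which the gaps between successive ternary digits $2$ are independent, a gap $l$ having probability proportional to $l^{-3}$. This last measure satisfies $\sigma([0,e^{-t}])\gg t^{-2}$, so it has no H\"older regularity.
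\end{example}

We study rational approximation to $\sigma$-typical points, a subject that goes back to questions of Mahler \cite{Mahler} and Kleinbock--Lindenstrauss--Weiss \cite{KLW}. For a non-increasing $\psi:\N\to\R_{\ge0}$, put
\[
N(s,n)=\bigl|\{(p,q)\in\Z^d\times\Z:\ 1\le q\le n,\ \|qs-p\|_\infty<\psi(q)\}\bigr|,\qquad \Psi(n)=2^d\sum_{q=1}^n\psi(q)^d,
\]
and let $W(\psi)$ be the set of $s$ such that $N(s,n)\to\infty$. By Khintchine's theorem \cite{Kh}, $W(\psi)$ is Lebesgue null or conull according as $\Psi$ is bounded or not. In the second case, Schmidt \cite{Sch} proved that $N(s,n)\sim\Psi(n)$ almost everywhere. The classical error term is $O(\Psi^{1/2}(\log\Psi)^{2+\eps})$, see \cite[Chapter 4]{Har}.

\begin{thm}[Khintchine and Schmidt under a first moment]\label{main}
Let $\lambda$ be an irreducible probability measure on $\Sim(\R^d)$ satisfying \eqref{moment}, and let $\sigma$ be a $\lambda$-stationary probability measure. For every non-increasing $\psi:\N\to\R_{\ge0}$,
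\[
\sigma(W(\psi))=\begin{cases}0&\text{if }\sum_q\psi(q)^d<\infty,\\ 1&\text{if }\sum_q\psi(q)^d=\infty.\end{cases}
\]
In the divergent case, for $\sigma$-almost every $s$ and every $\eps>0$, as $n\to\infty$,
\[
N(s,n)=\Psi(n)+O_{s,\psi,\eps}\bigl(\Psi(n)^{1/2}(\log\Psi(n))^{1/2+\eps}\bigr).
\]
\end{thm}

The error term is a case of the next result, which also shows that one cannot take $\eps=0$, whatever $d$ and $\sigma$ may be.

\begin{thm}[Integral test]\label{test}
Let $\sigma$ be as in Theorem \ref{main} and let $\Phi:[0,\infty)\to[1,\infty)$ be non-decreasing.
\begin{enumerate}
\item[(i)] Assume $\int_0^\infty\Phi^{-2}<\infty$. If $d=1$, assume also $\Phi(x)^2\gg x\log x\log\log x$ for large $x$. Then for every non-increasing $\psi$ and $\sigma$-almost every $s$,
\[N(s,n)=\Psi(n)+O\bigl(\Phi(\Psi(n))\bigr).\]
\item[(ii)] Assume $\int_0^\infty\Phi^{-2}=\infty$. Then there is a non-increasing $\psi$, depending only on $d$ and $\Phi$, such that $\Psi(n)\to\infty$ and, for $\sigma$-almost every $s$,
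\[\limsup_{n\to\infty}\frac{|N(s,n)-\Psi(n)|}{\Phi(\Psi(n))}=\infty.\]
\end{enumerate}
\end{thm}

The function $\sqrt{x\log x\log\log x}$ falls under (ii). So the only functions $\Phi$ left undecided occur for $d=1$ and oscillate around it. The moment condition is optimal too.

\begin{thm}[No weaker moment suffices]\label{sharp}
Let $\omega:\R_{\ge0}\to\R_{\ge0}$ satisfy $\omega(x)=o(x)$ at infinity. There is an irreducible $\lambda$ with $\int\omega(|\log r_\phi|)\,d\lambda<\infty$, having a stationary measure $\sigma$ on $[0,1]^d$ such that $\sigma(W(q\mapsto q^{-2}))=1$. If $d=1$, the same $\sigma$ satisfies $\sigma(W(\psi))=0$ for some non-increasing $\psi$ with $\sum\psi(q)=\infty$.
\end{thm}

We briefly review earlier work. Particular functions $\psi$ were treated by Weiss \cite{Weiss} and Kleinbock--Lindenstrauss--Weiss \cite{KLW} on the convergent side, and by Einsiedler--Fishman--Shapira \cite{EFS} and Simmons--Weiss \cite{SW} on the divergent side. Khalil--Luethi \cite{KL} obtained the dichotomy for certain rational systems of large dimension. B\'enard--He--Zhang proved it on the line \cite{BHZ1}, and then on $\R^d$ \cite[Theorem 1.1]{BHZ}, under the assumption
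\[
\int r_\phi^\eps+r_\phi^{-\eps}+\|b_\phi\|^\eps\,d\lambda(\phi)<\infty\quad\text{for some }\eps>0.
\]
They also showed that $N(s,n)\sim\Psi(n)$. Theorem \ref{main} weakens their hypothesis and strengthens their conclusion. The stronger conclusion is of interest already for the standard Cantor measure.

\emph{Other related topics.} Since \cite{BHZ}, Aggarwal--Gorodnik \cite{AG} have proved a weighted counting asymptotic, without error term, for products of finite systems with a common ratio; see also Zhang \cite{Zhang}. Shao \cite{Shao} has extended the dichotomy to $C^{1+\alpha}$ images of self-similar measures, keeping the exponential moment. For Hausdorff dimension, see He--Liao \cite{HL}.

\medskip
Our results rest on a dynamical statement. Let $X$ be the space of unimodular lattices in $\R^{d+1}$, with Haar probability measure $m_X$, and set
\[
a_t=\diag(e^{\frac t{d+1}}I_d,e^{-\frac{dt}{d+1}}),\qquad u(s)=\begin{pmatrix}I_d&s\\0&1\end{pmatrix},\qquad y_t=a_tu(s)\Z^{d+1}.
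\]
The main step of \cite{BHZ} is that $y_t$ equidistributes exponentially fast when $s$ has law $\sigma$. Under \eqref{moment} this is false. In the last example above, $y_t$ lies with probability $\gg t^{-2}$ in a cusp neighborhood of measure $O(e^{-t})$. We therefore write $\sigma$ as an average of \emph{Moran measures} (Definition \ref{moran}), in which the contraction ratios are frozen, and prove the following.

\begin{thm}[Coupling with independent lattices]\label{coupling}
Let $s$ be distributed according to a Moran measure. There is $c>0$ such that, for every sequence of times $t_j\ge1$ with $t_{j+1}\ge4t_j$, some extension of the probability space carries independent lattices $z_j$ of law $m_X$ satisfying almost surely
\[\dist(y_{t_j},z_j)\le e^{-ct_j}\quad\text{for all large }j.\]
\end{thm}

Freezing the ratios is an idea of Galicer--Saglietti--Shmerkin--Yavicoli \cite{GSSY}; Baker \cite{Baker} used such disintegrations in Diophantine approximation. Here it turns the heavy tails into deterministic losses $e^{o(t)}$. We then follow the three phases of \cite{BH1,BHZ1,BHZ} (positive dimension, bootstrap, spectral gap) for a walk whose steps are not identically distributed, and show that each phase tolerates these losses. We import three geometric statements from \cite{BHZ}, none of which involves $\lambda$ (Facts \ref{transverse}--\ref{charts}).

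As in \cite{BHZ}, the count is split according to the size of $q\psi(q)^d$, but each range is treated differently. In the small range, Theorem \ref{coupling} reduces the problem to Haar random lattices, for which we prove maximal inequalities with no logarithmic loss. In the big range, Poisson summation and non-concentration give better than square-root cancellation.

\medskip
\noindent\textbf{Structure of the paper.} Section \ref{s-not} fixes notations, and Section \ref{s-dis} constructs the disintegration. Sections \ref{s-reg}--\ref{s-equi} prove Theorem \ref{coupling}. Theorems \ref{main} and \ref{test}(i) are proved in Section \ref{s-count}, and Theorems \ref{test}(ii) and \ref{sharp} in Section \ref{s-opt}.

\section{Notations}\label{s-not}

\noindent\textbf{Metric.} Let $G=\SL_{d+1}(\R)$, with Lie algebra $\kg$ of dimension $D=d(d+2)$. The scalar product $\operatorname{tr}(A^TB)$ on $\kg$ defines a right-invariant metric on $G$, and hence a metric on $X$. We write $B_r$ for the ball of radius $r$ about $1\in G$, and $B_r^V$ for the ball about $0$ in a subspace $V\subseteq\kg$. The group $K=\{\diag(O,1):O\in O(d)\}$ commutes with $a_t$ and acts on $X$ by isometries preserving $m_X$. The closed unit ball of $\R^d$ is $\BB$. We denote by $\cP$ the space of real polynomials on $\R^d$ of degree at most $2d$, with norm $\|P\|=\sup_\BB|P|$.

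\medskip
\noindent\textbf{Lattices.} For $x\in X$, let $\inj(x)$ be the injectivity radius, $\sys(x)$ the length of a shortest non-zero vector, and $x^*$ the dual lattice. Duality preserves $m_X$. The functions $\log\sys(x)$ and $\log\sys(x^*)$ are Lipschitz. By reduction theory,
\begin{equation}\label{geom}
\inj(x)\gg\sys(x)^{d+1},\quad \sys(x^*)\gg\sys(x)^d,\quad m_X\{\sys\le r\}\asymp r^{d+1}\quad(0<r\le1).
\end{equation}

\noindent\textbf{Mixing.} For $f\in L^2(X)$ put
\[\|f\|_*=\|f\|_2+\sup_{g\ne1}\dist(g,1)^{-1/2}\|f\circ g-f\|_2 .\]
There is $c>0$ such that for all $g\in G$,
\begin{equation}\label{mix}
|\langle f\circ g,f'\rangle-m_X(f)m_X(f')|\ll\|g\|^{-c}\|f\|_*\|f'\|_* .
\end{equation}
With $L^2$ Sobolev norms this is the usual decay of matrix coefficients \cite[\S2.4]{KM96}. One gets \eqref{mix} by convolving $f$ and $f'$ with a bump function whose width is a small power of $\|g\|^{-1}$.

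\medskip
\noindent\textbf{Siegel transforms.} For an integrable $h$ on $\R^{d+1}$, let $\tilde h(x)=\sum_{w\in x\smallsetminus0}h(w)$, and let $\tilde h^{\rm pr}$ be the sum over primitive $w$. By Siegel's formula their means are $\int h$ and $\int h/\zeta(d+1)$. If $h$ is bounded, then
\begin{equation}\label{rogers}
\operatorname{Var}(\tilde h)\ll\|h\|_2^2\quad(d\ge2),\qquad \operatorname{Var}(\tilde h^{\rm pr})\ll\|h\|_2^2\quad(d=1,\ \supp h\text{ compact}),
\end{equation}
by Rogers \cite{Rog} and Kelmer--Yu \cite[Theorem 1]{KY} respectively.

\medskip
\noindent\textbf{Asymptotic notations.} Implied constants may depend on $d$, on the measure, on $\psi$, and on parameters fixed during a proof. In almost sure statements they may also depend on the sample point. We write $\langle x\rangle=\max(1,|x|)$.

\section{Moment and disintegration of self-similar measures}\label{s-dis}

\begin{definition}\label{moran}
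Let $(\phi_n)_{n\ge0}$ be independent random similarities, each taking finitely many values and having a deterministic ratio. Suppose that $\phi_0$ is deterministic and that $\phi_n\BB\subseteq\BB$ for $n\ge1$. Let $e^{-\tau_n}$ be the ratio of $\phi_0\cdots\phi_n$. Assume:
\begin{enumerate}
\item[(M1)] for some $\eta\in(0,1)$ and all $n\ge1$, $P\in\cP$, we have $\PP(\inf_{\phi_n\BB}|P|\ge\eta\|P\|)\ge\eta$;
\item[(M2)] $\tau_n/n$ converges to some $\ell\in(0,\infty)$.
\end{enumerate}
We call the law of $s=\lim\phi_0\cdots\phi_n(0)$ a \emph{Moran measure}.
\end{definition}

In this section, $\lambda$ and $\sigma$ are as in Theorem \ref{main}.

\begin{prop}\label{disint}
The measure $\sigma$ is an average of Moran measures. In particular, a Borel set that is null for all Moran measures is $\sigma$-null.
\end{prop}

We use a theorem of Bougerol--Picard \cite[Theorem 2.4]{BP}, which needs only irreducibility and the existence of $\sigma$. If $\chi_1,\chi_2,\dots$ are independent of law $\lambda$, then almost surely $r_{\chi_1\cdots\chi_n}\to0$ and $b_{\chi_1\cdots\chi_n}$ converges, and the limit has law $\sigma$.

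\begin{lemma}\label{logmoment}
The functions $\log r_\phi$ and $\log^+\|b_\phi\|$ are $\lambda$-integrable, and $\int\log r_\phi\,d\lambda<0$.
\end{lemma}

\begin{proof}
By \eqref{moment}, $\log r_\phi$ has a mean in $(-\infty,\infty]$. The corresponding random walk tends to $-\infty$, so the mean is negative. Next, $r_{\chi_1\cdots\chi_{n-1}}\|b_{\chi_n}\|\to0$. By the law of large numbers there is thus a constant $C$ such that almost surely $\log^+\|b_{\chi_n}\|\le Cn$ for large $n$. The second Borel--Cantelli lemma gives integrability.
\end{proof}

\begin{lemma}\label{zariski}
The support of $\sigma$ is Zariski dense in $\R^d$.
\end{lemma}

\begin{proof}
We argue as in \cite[Lemma 5.2]{BHZ}. Let $Z$ be the Zariski closure, and $H$ its stabilizer in $\Sim(\R^d)$, a closed subgroup. For $\phi\in\supp\lambda$ we have $\phi Z\subseteq Z$, so $\phi\in H$ by noetherianity. Place the origin at the fixed point of a contraction $\chi\in\supp\lambda$. When $n\to\infty$ with $O_\chi^n\to I_d$, the map $\chi^n\phi\chi^{-n}$ tends to the linear part of $\phi$. So $H$ contains both the linear part and the translation part of every $\phi\in\supp\lambda$. The vectors $w$ with $Z+w=Z$ form a linear subspace, which is therefore invariant under $\supp\lambda$. By irreducibility it is $\R^d$.
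\end{proof}

\begin{proof}[Proof of Proposition \ref{disint}]
Choose $w_1,\dots,w_p\in\supp\sigma$ such that no non-zero $P\in\cP$ vanishes at all of them. By compactness there is $\delta\in(0,1)$ such that every $P\in\cP$ satisfies $|P|\ge\delta\|P\|$ on at least one of the balls $w_i+2\delta\BB$. Put $R_*=2+\max\|w_i\|$. Fix $m$ so large that each set
\[
U_i=\{\phi:\ r_\phi\le\delta/(3R_*),\ \|b_\phi-w_i\|<\delta\}
\]
has positive $\lambda^{*m}$-measure. Elements of $U_i$ map $3R_*\BB$ into $w_i+2\delta\BB\subseteq R_*\BB$.

Let $\omega=(\omega_n)_{n\ge1}$ be independent $p$-tuples of law $(\lambda^{*m})^{\otimes p}$, and let $S$ be the shift. Independently, choose independent uniform indices $i_n\in\{1,\dots,p\}$. Form the cyclic products
\[
\chi_n=\omega_{n,i_n}\cdots\omega_{n,p}\,\omega_{n,1}\cdots\omega_{n,i_n-1}.
\]
The $\chi_n$ are independent of law $\lambda^{*mp}$, so $s=\lim\chi_1\cdots\chi_n(0)$ has law $\sigma$. We show that its law given $\omega$ is almost surely a Moran measure.

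The ratio $r_n$ of $\chi_n$ depends only on $\omega_n$. Let $\beta_n=1+\max\|b_{\chi_n}\|$, the maximum being over the $p$ values of $i_n$. By Lemma \ref{logmoment}, $\E\log\beta_n<\infty$, and
\[R(\omega)=\sum_{n\ge1}r_1\cdots r_{n-1}\beta_n=\beta_1+r_1R(S\omega)\]
is almost surely finite. Put $R_n=R(S^n\omega)\ge1$. Then $\chi_n(R_n\BB)\subseteq R_{n-1}\BB$.

Call $\omega_n$ good if it lies in $U_1\times\dots\times U_p$. In that case $r_n\le1/6$, $\beta_n\le\frac32R_*$, and $\chi_n(3R_*\BB)\subseteq w_{i_n}+2\delta\BB$. If $\omega_1,\dots,\omega_l$ are good, then $R_0\le2R_*+6^{-l}R_l$, and $R_l$ is independent of these $l$ tuples. Taking $l$ large, we see that
\[
\mathcal G=\{\omega_1\text{ is good and }R_1\le3R_*\}
\]
has positive probability. On $\mathcal G$ we also have $R_0\le3R_*$. Let $n_0<n_1<\cdots$ be the times at which $S^n\omega\in\mathcal G$. By the ergodic theorem, $n_j/j\to1/\PP(\mathcal G)$. Let $h_j$ be the homothety of ratio $R_{n_j}\in[1,3R_*]$, and set
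\[
\phi_0=\chi_1\cdots\chi_{n_0}h_0,\qquad \phi_j=h_{j-1}^{-1}\chi_{n_{j-1}+1}\cdots\chi_{n_j}h_j\quad(j\ge1).
\]
To make $\phi_0$ deterministic, include $i_1,\dots,i_{n_0}$ in the conditioning along with $\omega$. The $\phi_j$ are then independent with deterministic ratios, $\phi_j\BB\subseteq\BB$ for $j\geq1$, and $\phi_0\cdots\phi_j(0)\to s$.

We have $\phi_j\BB\subseteq h_{j-1}^{-1}(w_i+2\delta\BB)$, where $i=i_{n_{j-1}+1}$ is uniform, and $\|P\circ h_{j-1}^{-1}\|\gg\|P\|$. This gives (M1). Finally $\tau_j=-\sum_{n\le n_j}\log r_n+O(1)$, so (M2) follows from the law of large numbers.
\end{proof}

\section{Regularity of Moran measures}\label{s-reg}

From now on, except in the proof of Theorem \ref{sharp}, the point $s$ is as in Definition \ref{moran}. Let $\cF_n$ be the finite $\sigma$-algebra generated by $\phi_0,\dots,\phi_n$. The balls $\BB_n=\phi_0\cdots\phi_n\BB$ are nested, contain $s$, and have radius $e^{-\tau_n}$. We use (M2) in the form $\max_{i\le n}|\tau_i-\ell i|=o(n)$. All the terms $o(\cdot)$ in the exponents below come from this, so they are deterministic and uniform in the other variables.

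\begin{lemma}[Non-concentration near subvarieties]\label{nonconc}
There is $c_0\in(0,1]$ such that for $0\le n\le m$, $P\in\cP\smallsetminus0$ and $r\ge e^{\tau_n-\tau_m}$,
\[
\PP\Bigl(\inf_{\phi_{n+1}\cdots\phi_m\BB}|P|\le r\|P\|\Bigr)\le e^{o(m)}r^{c_0}.
\]
\end{lemma}

\begin{proof}
We may assume $r<1$. Put $P_i=P\circ\phi_{n+1}\cdots\phi_i$. As $\deg P\le2d$, we have $\|P_i\|\ge\eta'e^{2d(\tau_n-\tau_i)}\|P\|$ for some $\eta'=\eta'(d)\in(0,1)$. Let $j\in[n,m]$ be the least index with $\eta\eta'e^{2d(\tau_n-\tau_j)}\le r$. For $n\le i<j$, (M1) shows that, given $\cF_i$, we have $\inf_{\phi_{i+1}\BB}|P_i|>r\|P\|$ with probability at least $\eta$. This outcome excludes the event in the statement, which thus has probability at most $(1-\eta)^{j-n}$. Finally $2d\ell(j-n)\ge|\log r|-o(m)$.
\end{proof}

In particular, for fixed $C$, all $n\le CT$ and $r\ge e^{-CT}$, and any $\cF_n$-measurable $P\in\cP\smallsetminus0$,
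\begin{equation}\label{nc}
\PP\bigl(|P(s)|\le r\sup\nolimits_{\BB_n}|P|\ \big|\ \cF_n\bigr)\le e^{o(T)}r^{c_0}.
\end{equation}

We now introduce the walk. To a similarity $\phi$ attach $g_\phi=k_\phi^{-1}a_{-\log r_\phi}u(b_\phi)$, where $k_\phi=\diag(O_\phi,1)$. Then $g_{\phi\phi'}=g_{\phi'}g_\phi$. Put $x_n=g_{\phi_0\cdots\phi_n}\Z^{d+1}$. For $m\le n$,
\begin{equation}\label{step}
x_n=gx_m,\qquad g=k^{-1}a_\tau u(b),\quad \tau=\tau_n-\tau_m,\quad b=\phi_{m+1}\cdots\phi_n(0),
\end{equation}
where $(k,b)\in K\times\BB$ is independent of $\cF_m$. Moreover, with $k_n=k_{\phi_0\cdots\phi_n}$ and $s_n=\lim_i\phi_{n+1}\cdots\phi_i(0)\in\BB$,
\begin{equation}\label{cocycle}
y_t=k_na_{t-\tau_n}u(s_n)x_n .
\end{equation}

\section{Effective recurrence}

The steps of the walk have no uniform moment bound, so we do not use a Margulis function. We run the flag argument of Kleinbock--Margulis \cite{KM98} along the nested balls $\BB_n$. See \cite{DFSU} for another version with subexponential losses.

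\begin{prop}\label{recurrence}
For every $\eps\in(0,1)$ there is $c>0$ such that, for large $T$ and all $g=\diag(e^{t_1},\dots,e^{t_d},e^{-\sum t_i})$ with $t_i\in[0,T]$,
\[\PP\bigl(\sys(gu(s)\Z^{d+1})<e^{-\eps T}\bigr)\le e^{-cT}.\]
\end{prop}

\begin{proof}
For a rational subspace $V\subseteq\R^{d+1}$, let $w_V$ be the wedge product of a basis of $V\cap\Z^{d+1}$, and put $P_V(y)=\|gu(y)w_V\|$. We have $P_V=1$ for $V=0$ and $V=\R^{d+1}$. The coordinates of $u(y)w_V$ are affine functions of $y$ with integer coefficients. If $1\le\dim V\le d$, one of those indexed by a subset of $\{1,\dots,d\}$ is non-zero, and $g$ does not contract it. Hence $\sup_{\BB_0}P_V\ge\rho_0$, where $\rho_0\in(0,1)$ depends only on $\BB_0$.

Let $n_*=\lceil2(d+1)T/\ell\rceil$. Then $gu(y-y')g^{-1}$ is bounded for $y,y'\in\BB_{n_*}$, so $P_V(s)\gg\sup_{\BB_{n_*}}P_V$.

Start with the flag $\{0,\R^{d+1}\}$. Call a rational subspace \emph{addable} if it is not in the current flag but is comparable, for inclusion, with all its members. At each time $n=1,\dots,n_*$, as long as some addable $V$ satisfies $\sup_{\BB_n}P_V<\rho_0$, add the first such $V$ in a fixed enumeration. At most $d$ subspaces are added in total.

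If $V$ is added at time $n$, it was addable at all earlier times, so $\sup_{\BB_{n-1}}P_V\ge\rho_0$. Therefore $\sup_{\BB_n}P_V\gg e^{\tau_{n-1}-\tau_n}=e^{-o(T)}$. Apply \eqref{nc} at this stopping time to the largest coordinate of $gu(\cdot)w_V$. We find that, outside an event of probability $e^{-c_0\eps T/2+o(T)}$, all members of the final flag satisfy $e^{-\eps T/2}\le P_V(s)\le1$. Subspaces that are still addable satisfy $P_V(s)\gg1$.

Let $w\in\Z^{d+1}\smallsetminus0$, and let $V$ be the largest member of the final flag not containing $w$. Then $V'=V+\R w$ is either a member or addable. Hence $\|gu(s)w\|\ge P_{V'}(s)/P_V(s)\gg e^{-\eps T/2}$.
\end{proof}

Call a sequence of events $E_n$ \emph{overwhelming} if $\PP(E_n^c)\le e^{-cn}$ for some $c>0$ and all large $n$.

\begin{cor}\label{dioph}
Let $\eps>0$.
\begin{enumerate}
\item[(i)] The events $\{\inj(x_n)\ge e^{-\eps n}\}$ are overwhelming.
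\item[(ii)] Almost surely, $\dist(\bm\cdot s,\Z)\prod_i\langle m_i\rangle\gg\|\bm\|^{-\eps}$ for all $\bm\in\Z^d\smallsetminus0$.
\end{enumerate}
\end{cor}

\begin{proof}
For (i), apply the proposition to $a_{\tau_n}$, and use \eqref{cocycle} and \eqref{geom}.

For (ii), suppose that $|m_0-\bm\cdot s|\prod_{i=1}^d\langle m_i\rangle<\|\bm\|^{-\eps}$ with $m_0\in\Z$. Put $\eps'=\eps/(d+1)$, and choose integers $t_i\ge0$ with $e^{t_i}\asymp\langle m_i\rangle\|\bm\|^{\eps'}$. The dual of $gu(s)\Z^{d+1}$ contains the vector $((e^{-t_i}m_i)_i,e^{\sum t_i}(m_0-\bm\cdot s))$, of norm $O(\|\bm\|^{-\eps'})$, while $\max t_i\asymp\log\|\bm\|$. By \eqref{geom}, the proposition, and Borel--Cantelli over the integer vectors $(t_i)$, this happens for only finitely many $\bm$. In particular $\bm\cdot s\notin\Z$ for $\bm\neq0$, and (ii) follows.
\end{proof}

\section{Positive dimension}

\begin{definition}
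The walk \emph{reaches} $\alpha>0$ if there is $\gamma\in(0,\ell]$ such that, for every $\gamma'\in(0,\gamma)$, there are overwhelming events $E_n\in\cF_n$ satisfying, for large $n$,
\begin{equation}\label{reach}
\PP(E_n\cap\{x_n\in B_ry\})\le r^{\alpha D}\qquad\text{for all }y\in X,\ r\in[e^{-\gamma n},e^{-\gamma'n}].
\end{equation}
\end{definition}

Suppose that \eqref{reach} holds with an extra factor $e^{o(n)}$, and with events that depend on $r$ but are overwhelming uniformly in $r$. Then the walk reaches every $\alpha'<\alpha$. Indeed, it suffices to intersect the events attached to the $O(n)$ scales $2^{-i}e^{-\gamma'n}$. So we may work with one scale at a time.

\begin{prop}\label{positive}
The walk reaches some $\alpha>0$.
\end{prop}

\begin{proof}
The argument is adapted from \cite[Section 6]{BHZ}. Let $r\in[e^{-\ell n},e^{-\gamma'n}]$ and $\eps=c_0/(16D)$. Use \eqref{step} with $m=n-\lfloor|\log r|/(3\ell)\rfloor\ge n/2$, so that $e^\tau=r^{-1/3}e^{o(n)}$. The event $\{\inj(x_m)\ge r^\eps\}$ is overwhelming. We condition on an atom of $\cF_m$ contained in it.

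Cut $K\times\BB$ into $O(r^{-2\eps D})$ cells of diameter at most $r^{2\eps}$. Suppose that $(k,b)$ and $(k',b')$ lie in the same cell and both send $x_m$ into $B_ry$. Then
\[u(b')x_m=hk'k^{-1}u(b)x_m\quad\text{for some }h\in G\text{ with }\dist(h,1)\ll e^\tau r\le r^{1/2}.\]
The element $u(-b')hk'k^{-1}u(b)$ fixes $x_m$ and lies within $O(r^{2\eps})$ of the identity, so it is the identity. The last column of $u(b'-b)=hk'k^{-1}$ gives $\|b'-b\|\ll r^{1/2}$.

Thus $x_n\in B_ry$ confines $b$ to $O(r^{-2\eps D})$ balls of radius $r^{1/4}\ge e^{-\tau}$. By Lemma \ref{nonconc}, this has probability at most $e^{o(n)}r^{c_0/4-2\eps D}=e^{o(n)}r^{c_0/8}$.
\end{proof}

\section{Dimensional bootstrap}

\begin{prop}[High dimension]\label{high}
The walk reaches every $\alpha<1$.
\end{prop}

\subsection{Non-concentration, multislicing and charts}
Decompose $\kg=\kg_-\oplus\kg_0\oplus\kg_+$ so that $\Ad(a_t)$ acts on the summands by $e^{-t},1,e^t$. Put
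\[V_1(b)=\Ad(u(-b))\kg_-,\qquad V_2(b)=\Ad(u(-b))(\kg_-\oplus\kg_0).\]
These have dimensions $d$ and $D-d$. Transposition is an isometry of $\kg$ that sends $V_1(b)$ to $V_2(b)^\perp$. For subspaces $F_i$, we write $\|F_1\wedge\dots\wedge F_j\|$ for the norm of the wedge product of unit multivectors representing them. We need the following three results.

\begin{fact}[{\cite[Proposition 7.6]{BHZ}}]\label{transverse}
For every $d$-dimensional subspace $W\subseteq\kg$, there are $b_1,\dots,b_{d+1}\in\R^d$ such that $\kg=V_1(b_1)\oplus\dots\oplus V_1(b_{d+1})\oplus W$.
\end{fact}

\begin{fact}[{Multislicing; a case of \cite[Proposition 7.14]{BHZ}, based on \cite{BH1,BH2}}]\label{slicing}
Let $\kappa>0$, and let $\eps,\rho>0$ be small enough in terms of $d,\kappa$. Let $V=(V_1\subseteq V_2)$ be a random flag in $\kg$ with dimensions $d$ and $D-d$. Assume that for $F=V_1$ and for $F=V_2^\perp$, independent copies $F_i$ of $F$ satisfy
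\begin{equation}\label{mnc}
\PP(\|F_1\wedge\dots\wedge F_{d+1}\wedge W\|\le\delta)\le\rho^{-\eps}\delta^\kappa\qquad(\dim W=d,\ \delta\ge\rho).
\end{equation}
Let $\alpha\in[\kappa,1-\kappa]$. Let $\nu$ be a measure on $B_1^\kg$, of mass at most $1$, giving mass at most $\rho^{-\eps}\delta^{\alpha D}$ to every ball of radius $\delta\in[\rho^{3/5},\rho^{2/5}]$. Then for all $V$ outside an event of probability at most $\rho^\eps$, there is $A_V\subseteq\kg$ with $\nu(\kg\smallsetminus A_V)\le\rho^\eps$ such that
\[
\sup_{w\in\kg}\nu\bigl(A_V\cap(\mathcal B_V+w)\bigr)\le\Leb(\mathcal B_V)^{\alpha+\eps},\quad\text{where }\mathcal B_V=B^{V_1}_{\rho^{2/5}}+B^{V_2}_{\rho^{1/2}}+B^{\kg}_{\rho^{3/5}}.
\]
\end{fact}

\begin{fact}[{Linearizing charts; \cite[Lemma 7.15]{BHZ}, from \cite{BH2}}]\label{charts}
For small $\delta>0$ there is a measurable map $\varphi:\{\inj\ge\delta\}\to B_1^\kg$ with the following properties for $0<r<\delta$. The preimage of a ball of radius $r$ is covered by $O(1)$ balls of radius $r$. If $g\in G$ satisfies $B^\kg_{\delta^2}\subseteq\Ad(g)B_r^\kg\subseteq B_\delta^\kg$, then each set $gB_ry\cap\{\inj\ge\delta\}$ is covered by the preimages of $O(1)$ translates of $\Ad(g)B_r^\kg$.
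\end{fact}

\begin{lemma}\label{flag}
Let $b$ and $\tau$ be as in \eqref{step}. For $F=V_1(b)$ or $F=V_2(b)^\perp$, and $e^{-\tau}\le\delta\le1$, the left side of \eqref{mnc} is at most $e^{o(n)}\delta^{c_0/(d+1)}$.
\end{lemma}

\begin{proof}
By transposition it suffices to treat $V_1$. For $b_i\in\BB$, the norm in \eqref{mnc} is comparable to $|P_W(b_1,\dots,b_{d+1})|$, where $P_W$ is a polynomial of degree at most $2d$ in each $b_i$. By Fact \ref{transverse} and compactness of the Grassmannian, its largest coefficient is $\gg1$. Substitute the independent variables $b_i$ one at a time. By Lemma \ref{nonconc}, the probability that a given substitution multiplies the size of the largest coefficient by less than $C\delta^{1/(d+1)}$ is at most $e^{o(n)}\delta^{c_0/(d+1)}$, for any fixed $C$.
\end{proof}

\subsection{Dimension increment}
\begin{proof}[Proof of Proposition \ref{high}]
Let $0<\kappa\le c_0/(20(d+1))$ be so small that the walk reaches $\kappa$, and take $\eps$ from Fact \ref{slicing}. Suppose that the walk reaches $\alpha\in[\kappa,1-\kappa]$, with parameter $\gamma$. We show that it reaches $\alpha+\eps/2$. As $\kappa$ can be arbitrarily small, this proves the proposition.

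Let $r\in[e^{-\gamma n/4},e^{-\gamma'n}]$ and $\rho=r^2$. Use \eqref{step} with $m=n-\lfloor|\log\rho|/(10\ell)\rfloor\ge n/2$. Then
\[e^\tau=\rho^{-1/10}e^{o(n)},\qquad[\rho^{3/5},\rho^{2/5}]\subseteq[e^{-\gamma m},e^{-\gamma'm/2}].\]
Let $E_m$ be the event in \eqref{reach} for the latter range, and put $E'=E_m\cap\{\inj(x_m)\ge\rho^{1/3}\}$. Take the chart $\varphi$ with $\delta=\rho^{1/3}$, and let $\nu$ be the image of $\PP|_{E'}$ under $\varphi(x_m)$.

By Fact \ref{charts}, $\nu$ satisfies the hypothesis of Fact \ref{slicing} for large $n$. So does the flag $V=(V_1(b),V_2(b))$. Indeed, Lemma \ref{flag} gives \eqref{mnc} for $\delta\ge\rho^{1/20}$, and its case $\delta=\rho^{1/20}$ gives \eqref{mnc} for $\rho\le\delta\le\rho^{1/20}$. Let $E\in\cF_n$ be the event that $E'$ holds, $V$ is not exceptional, and $\varphi(x_m)\in A_V$. Since $V$ is independent of $\cF_m$, we have $\PP(E'\smallsetminus E)\le2\rho^\eps$. So $E$ is overwhelming, uniformly in $r$.

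Now condition on $(k,b)$ and put $g'=u(-b)a_{-\tau}$. The condition $x_n\in B_ry$ reads $x_m\in g'B_rky$. The set $\Ad(g')B_r^\kg$ lies between $B^\kg_{\rho^{2/3}}$ and $B^\kg_{\rho^{1/3}}$, and is covered by $e^{o(n)}$ translates of $\mathcal B_V$. As $\Leb(\mathcal B_V)\asymp r^D$, Facts \ref{slicing} and \ref{charts} give
\[\PP(E\cap\{x_n\in B_ry\})\le e^{o(n)}r^{(\alpha+\eps)D}.\qedhere\]
\end{proof}

\section{From high dimension to independence}\label{s-equi}

Write $\cF(t)=\cF_{\lfloor t/\ell\rfloor}$.

\begin{prop}[Conditional equidistribution]\label{equi}
There is $c>0$ such that for large $t$ and every $1$-Lipschitz $f:X\to[-1,1]$,
\[\E\,\bigl|\E[f(y_t)\mid\cF(t/2)]-m_X(f)\bigr|\le e^{-ct}.\]
\end{prop}

\begin{proof}
We follow the smoothing argument of \cite[Section 8]{BHZ}. We may assume $m_X(f)=0$. Let $\kappa>0$ be small, and let $\gamma$ be attached to $\alpha=1-\kappa$ by Proposition \ref{high}. For $\theta\in(0,1/4)$ put
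\[n=\lfloor(1-\theta)t/\ell\rfloor,\qquad\tau=t-\tau_n=\theta t+o(t),\qquad r=e^{-2\theta t}.\]
Fix $\theta$ so small that $r\ge e^{-\gamma n}$. Let $E_n$ be an overwhelming event on which \eqref{reach} holds at scale $r$ and $\inj(x_n)\ge r^{1/2}$. Let $\nu$ be the image of $\PP|_{E_n}$ under $x_n$. The average of $g_\star\nu$ over $g\in B_r$ has density $O(r^{-\kappa D})$ with respect to $m_X$.

By \eqref{cocycle}, $\E[f(y_t)\mid\cF_n]=F_{k_n}(x_n)$, where $F_k(x)=\E f(ka_\tau u(s_n)x)$. This function is $O(1)$-Lipschitz in $k$ and $O(e^\tau)$-Lipschitz in $x$. If $s_n'$ is an independent copy of $s_n$, then
\[\|F_k\|_2^2=\E\,\langle f\circ k\circ u(e^\tau(s_n-s_n')),f\circ k\rangle.\]
By Lemma \ref{nonconc}, $\|s_n-s_n'\|\ge e^{-\tau/2}$ outside an event of probability $e^{-c_0\tau/2+o(t)}$. So \eqref{mix} gives $\|F_k\|_2\le r^{c_1}$ for large $t$, with $c_1>0$ independent of $\kappa$ and $\theta$. Replace $k_n$ by the nearest point in an $r^\kappa$-net of $K$, sum over the net, and replace $\nu$ by the above average. This gives
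\[
\E|F_{k_n}(x_n)|\ll\PP(E_n^c)+r^\kappa+r^{-\kappa D}\bigl(re^\tau+r^{c_1-\kappa D}\bigr).
\]
For small $\kappa$ this decays exponentially in $t$. It remains to note that $\cF(t/2)\subseteq\cF_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{coupling}]
Let $\mathcal W(\nu,\nu')$ be the minimum of $\E\min(1,\dist)$ over all couplings of $\nu$ and $\nu'$. For small $h>0$, choose $O(h^{-D})$ functions $f_i\ge0$, each $h^{-O(1)}$-Lipschitz and supported in a ball of radius $2h$, such that $\sum f_i\le1$ with equality on $\{\inj\ge h\}$. Matching $f_i\nu$ with $f_im_X$ as far as their masses allow, we get
\[\mathcal W(\nu,m_X)\le4h+m_X\{\inj<h\}+\sum_i|\nu(f_i)-m_X(f_i)|.\]
Define $y_t'$ like $y_t$, but with $s$ replaced by the center of $\BB_{\lfloor2t/\ell\rfloor}$. It is $\cF(2t)$-measurable, and $\dist(y_t,y_t')\ll e^{-t/2}$. Let $\nu_t$ be its law given $\cF(t/2)$. Taking $h=e^{-c't}$ with $c'$ small, Proposition \ref{equi} gives $\E\,\mathcal W(\nu_t,m_X)\ll e^{-3ct}$ for some $c\in(0,1/4)$.

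We conclude in the manner of Berkes--Philipp \cite{BePh}. On each atom of $\cF(t_j/2)$, choose an optimal coupling of $\nu_{t_j}$ and $m_X$. Sample $z_j$ from its conditional law given $y'_{t_j}$, using a new independent uniform variable $U_j$. Given $\cF(t_j/2)$ and $U_1,\dots,U_{j-1}$, the lattice $z_j$ has law $m_X$. These data determine $z_1,\dots,z_{j-1}$, because $2t_{j-1}\le t_j/2$. So the $z_j$ are independent. By Markov's inequality and Borel--Cantelli, almost surely $\dist(y'_{t_j},z_j)\le e^{-2ct_j}$ for large $j$.
\end{proof}

\section{Quantitative Khintchine dichotomy from the coupling}\label{s-count}

\subsection{Blocks and tubes}
We may assume $\psi>0$, since otherwise $N$ and $\Psi$ are bounded. The \emph{blocks}
\[I_k=\{q\ge1:\ e^k\le q/\psi(q)<e^{k+1}\}\qquad(k\in\Z)\]
are consecutive finite intervals of integers. We ignore the empty ones and the finitely many others with $k<1$. Put $q_k=\min I_k$, $\delta_k=\psi(q_k)$ and $v_k=q_k\delta_k^d$. On $I_k$ we have $q\le eq_k$ and $\psi(q)\ge\delta_k/e$. For $n\in I_k$ and $x\in X$, set
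\begin{gather*}
\Omega_{k,n}=\{(y,z)\in\R^d\times\R:\ q_k-1<z\le n,\ \|y\|_\infty<\psi(\lceil z\rceil)\},\\
E_{k,n}(x)=|x\cap\Omega_{k,n}|-\Leb(\Omega_{k,n}),\qquad E_k^*=\max_{n\in I_k}|E_{k,n}|.
\end{gather*}
We drop the index $n$ when $n=\max I_k$. Recalling that $y_0=u(s)\Z^{d+1}$, we have
\begin{equation}\label{split}
N(s,n)-\Psi(n)=\sum_{j<k}E_j(y_0)+E_{k,n}(y_0)+O(1)\qquad(n\in I_k).
\end{equation}
The sets $\{q_j/2<z\le q_j,\ \delta_j/2\le\|y\|_\infty<\delta_j\}$ have volume $\asymp v_j$ and lie in the region $\|y\|_\infty<\psi(\lceil z\rceil)$. They have bounded overlap, since $z/\|y\|_\infty\asymp e^j$ on them. Hence
\begin{equation}\label{sumv}
\sum_{j\le k}v_j\ll\Psi(q_k).
\end{equation}

A \emph{tube} is a set $A=\{(y,z):z\in J,\ \|y\|_\infty<\varphi(z)\}$, where $J$ is an interval and $\varphi:\R\to\R$ is non-increasing. It is \emph{bounded} if $\varphi$ and the endpoints of $J$ are $O(1)$. Extending $\varphi$ by constants outside the block, we see that $a_k\Omega_{k,n}$ is a bounded tube dilated by $v_k^{1/(d+1)}$.

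For $0<h\le1$, define tubes $A^\pm$ by $\varphi^\pm(z)=\varphi(z\mp h)\pm h$, with $J^\pm$ obtained by lengthening or shortening $J$ by $h$ at both ends. With $C_h=[-h,h]^{d+1}$, monotonicity of $\varphi$ gives, for a bounded tube,
\begin{equation}\label{tube}
A^-+C_h\subseteq A,\qquad A+C_h\subseteq A^+,\qquad\Leb(A^+\smallsetminus A^-)\ll h.
\end{equation}

\subsection{Big blocks}
Fix $\gamma>0$. Call $k$ \emph{big} if $v_k\ge e^{\gamma k}$, and \emph{small} otherwise.

\begin{prop}\label{big}
Let $\beta=c_0/100$. Almost surely, $E_k^*(y_0)\ll v_k^{1/2-\beta}$ for all big $k$.
\end{prop}

\begin{proof}
Let $k$ be big and large, and write $Q,\delta,v$ for $q_k,\delta_k,v_k$. Since $\delta\ll1$, we have $v\ll Q\ll e^k$ and $\delta^{-1}\ll e^k$. In particular $\log v\asymp k$. For $\bm\in\Z^d$ put $\Pi(\bm)=\prod_{i=1}^d\langle m_i\rangle$, and let
\[
\mathcal D_k=\{y\in\R^d:\ \Pi(\bm)\dist(\bm\cdot y,\Z)\ge v^{-\beta}\text{ whenever }0<\|\bm\|\le e^{3k}\}.
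\]
By Corollary \ref{dioph}(ii), almost surely $s\in\mathcal D_k$ for all large big $k$.

\emph{Poisson summation.} The map $(y,z)\mapsto(y/\delta,z/Q)$ sends $\Omega_{k,n}$ to a bounded tube $A$, with $J\subseteq[0,3]$ and $\varphi$ independent of $n$. It sends $y_0$ to a lattice of covolume $1/v$, whose dual consists of the vectors
\[\zeta=(\delta\bm,\theta),\qquad\theta=Q(m_0-\bm\cdot s),\qquad(\bm,m_0)\in\Z^{d+1}.\]
Put $h=v^{-1/2-\beta}$ and $H=v^{1/2+2\beta}$. Let $\chi_h$ be a fixed smooth probability density on $C_1$, rescaled to $C_h$. Then $\one_{A^-}*\chi_h\le\one_A\le\one_{A^+}*\chi_h$, and we apply Poisson summation to the outer functions. There are $O(e^{dk}R^{d+1})$ dual vectors of norm at most $R\ge1$. So, by rapid decay of $\hat\chi_h$, those with $\|\zeta\|>H$ contribute $O(1)$. The other non-zero ones have $\bm\ne0$, because $Q>H$. We have
\[
v\,\widehat{\one_{A^\pm}}(\zeta)=v\int_{J^\pm}\prod_{i=1}^d\frac{\sin(2\pi\delta m_i\varphi^\pm(z))}{\pi\delta m_i}\,e^{-2\pi\mathrm i\theta z}dz=\frac{Q}{\Pi(\bm)}\int_{J^\pm}w^\pm_\bm(z)e^{-2\pi\mathrm i\theta z}dz,
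\]
where $w_\bm^\pm=O(1)$ depends on neither $s$ nor $n$. Let $S_\bm(\theta)\ll1$ be the supremum of the modulus of the last integral, over both signs and all intervals of integration in $[-1,4]$. By \eqref{tube},
\begin{equation}\label{poisson}
E_k^*(y_0)\ll v^{1/2-\beta}+\sum_{0<\|\zeta\|\le H}\frac{Q}{\Pi(\bm)}S_\bm(\theta).
\end{equation}

Call $(\bm,\theta)$ \emph{resonant} if $S_\bm(\theta)>v^{-5\beta}$. For a fixed $\bm$, sign and interval, the integral is $O(1)$-Lipschitz in $\theta$, and has $L^2$ norm $O(1)$ by Plancherel. So it exceeds $v^{-5\beta}/2$ in modulus only within $O(v^{15\beta})$ unit intervals. It suffices to consider endpoints in a grid of mesh $v^{-6\beta}$. Hence, for each $\bm$, the resonant $\theta$ lie in $O(v^{27\beta})$ deterministic unit intervals.

\emph{Non-resonant terms.} Split the sum in \eqref{poisson} into $O(k^{d+1})$ dyadic classes
\[H_i\le\langle m_i\rangle<2H_i,\qquad\Theta\le\langle\theta\rangle<2\Theta,\]
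with $H_i\ll e^{2k}$ and $\Theta\le H$. Fix a class and put $\Pi=\prod H_i$. Let $y\in\mathcal D_k$. The numbers $m_0-\bm\cdot y$ with $|m_i|<2H_i$ for $1\le i\le d$ include $0$, and are $\gg v^{-\beta}/\Pi$ apart. So for any constant $C$,
\begin{equation}\label{gap}
\bigl|\{(\bm,m_0)\ne0:\ |m_i|<2H_i,\ |m_0-\bm\cdot y|\le C\Theta/Q\}\bigr|\ll v^\beta\Theta\,\Pi/Q .
\end{equation}
When $s\in\mathcal D_k$, the non-resonant terms of the class therefore contribute $O(v^{-4\beta}\Theta)=O(v^{1/2-2\beta})$.

\emph{Resonant terms.} Let $j$ be the least index with $e^{-\tau_j}\le\Theta/(Q\max H_i)$. Then $j\asymp k$, and equality holds up to a factor $e^{o(k)}$. Condition on an atom of $\cF_j$ such that $\BB_j$ contains some $y\in\mathcal D_k$. A pair $(\bm,m_0)$ that falls in the class for some $s\in\BB_j$ is counted in \eqref{gap}. For such a pair, $\theta$ is an affine function of $s$ whose oscillation on $\BB_j$ is at least $e^{-o(k)}\Theta$. By \eqref{nc}, it lies in a given unit interval with conditional probability at most $e^{o(k)}\Theta^{-c_0}$. So the expected contribution of the resonant terms of the class, on the event $\{s\in\mathcal D_k\}$, is at most
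\[e^{o(k)}v^{28\beta}\Theta^{1-c_0}\le v^{29\beta}H^{1-c_0}\le v^{1/2-2\beta}.\]

By Markov's inequality, the probability that $s\in\mathcal D_k$ and the sum in \eqref{poisson} exceeds $v^{1/2-\beta}$ is $O(k^{d+1}e^{-\beta\gamma k})$. Borel--Cantelli ends the proof.
\end{proof}

\subsection{One block and a Haar random lattice}

\begin{lemma}\label{oneblock}
For $M$ larger than a constant, $m_X\{E_k^*>M\}\ll v_k/M^2$. If $d=1$, this holds for all $M>0$, and moreover
\begin{equation}\label{planar}
E_k^*(x)\ll\sqrt{v_k}\,/\sys(a_kx).
\end{equation}
\end{lemma}

\begin{proof}
Write $v=v_k$. First let $d=1$, and put $R=\sqrt v$ and $\rho=\sys(a_kx)$. The lattice $a_kx$ has a fundamental domain of diameter $O(1/\rho)$. If $R\rho$ is large, \eqref{planar} follows from \eqref{tube} with $h\asymp1/(R\rho)$. If $R\rho\ll1$, the area of the tube is $O(R/\rho)$. Its lattice points are non-zero and lie on $O(1)$ lines parallel to a shortest vector, so there are $O(R/\rho)$ of them. This proves \eqref{planar}, and \eqref{geom} gives the tail bound.

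Now let $d\ge2$. It suffices to bound $m_X\{E_k^*>CM\}$ for a constant $C$ and $M\ge\max(1,\sqrt v)$. If $v\le2M$, use $E_k^*\le|E_k|+O(v)$, Chebyshev's inequality and \eqref{rogers}. Otherwise choose an integer $L\ge1$ with $2^L\asymp v/M$, and note that $L\ll M$. For $0\le l\le L$, cut $\Omega_k$ into $2^l$ pieces of equal length in $z$. Pieces of level $L$ have volume $O(M)$. So, by monotonicity and binary expansion,
\[
E_k^*(x)\le O(M)+\sum_{l=0}^L\ \max_{A\text{ of level }l}\bigl||x\cap A|-\Leb(A)\bigr|.
\]

Take a Schwartz function $\chi$ with $\int\chi=1$ and $\supp\hat\chi\subseteq C_1$. Let $\chi_l$ be $\chi$ rescaled, with the same integral, to the lengths $L^{-3}\delta_k$ in $y$ and $L^{-3}2^{-l}q_k$ in $z$. By Siegel's formula, $x^*$ has a non-zero point in $\supp\hat\chi_l$ with probability
\[\ll L^{3(d+1)}2^l/v\ll L^{3(d+1)}2^{-L}v/M^2 .\]
Suppose it has none. For a piece $A$ of level $l$, put $h_A=\one_A-\one_A*\chi_l$. Poisson summation gives
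\[|x\cap A|-\Leb(A)=\tilde h_A(x)+h_A(0).\]
We have $\int h_A=0$ and $\|h_A\|_\infty\ll1$. Also $\|h_A\|_1\ll L^{-3}2^{-l}v$, by \eqref{tube} applied after translating and rescaling $A$. By \eqref{rogers}, the probability that $|\tilde h_A|>M/L$ for some $A$ of level $l$ is $O(L^{-1}v/M^2)$. Summing both exceptional probabilities over $l$ gives $O(v/M^2)$.
\end{proof}

\subsection{Sums of blocks}

\begin{prop}\label{maximal}
Let $\mathcal K$ be a finite set of blocks with $\sum_{k\in\mathcal K}v_k\le W$. Let $(z_k)_{k\in\mathcal K}$ be taken from an independent family of lattices of law $m_X$, repetitions being allowed. Let $M>0$. If $d=1$, assume that $W$ is large and that
\[W\log W\log\log W\le M^2\le W\log^2W.\]
Then, for a constant $C$,
\[
\PP\Bigl(\max_{j}\Bigl|\sum_{k\in\mathcal K,\,k\le j}E_k(z_k)\Bigr|>CM\Bigr)\ll\frac W{M^2}.
\]
\end{prop}

\begin{proof}
We use a martingale decomposition in the style of McLeish \cite{McL}. Realize each member of the independent family as $u(w)z'$, where $w$ is uniform in $[0,1)^d$, $z'$ has law $m_X$, and all these variables are independent. For $i\ge0$, let $w^{(i)}$ be the corner of the dyadic cube of side $2^{-\lceil i/\log2\rceil}\asymp e^{-i}$ containing $w$. Let $\E_i$ be the expectation given all the $z'$ and all the $w^{(i)}$. Put $\E_i=\E$ for $i<0$, and $\Delta_i=\E_i-\E_{i-1}$.

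Let $Y=f(a_ku(w)z')$ with $k\ge0$. For $i\ge0$, let $w'$ be a copy of $w$ that is conditionally independent given $w^{(i)}$, and put $g=u(e^k(w-w'))$. Integrating over $z'$ gives
\[
\|\E_iY\|_2^2=\E\langle f\circ g,f\rangle,\qquad\|Y-\E_iY\|_2^2=\tfrac12\E\|f\circ g-f\|_2^2 .
\]
If $i\le k$, then $\|g\|\gg e^{(k-i)/2}$ outside an event of probability $O(e^{-(k-i)/2})$. If $i\ge k$, then $\dist(g,1)\ll e^{k-i}$. By \eqref{mix}, for some $c>0$,
\begin{equation}\label{mixingale}
\|\E_iY-\E Y\|_2\ll e^{-c(k-i)}\|f\|_*\ \ (i\le k),\qquad\|\Delta_{k+m}Y\|_2\ll e^{-c|m|}\|f\|_*\ \ (m\in\Z).
\end{equation}
The first bound also holds for $Y=f(a_ku(w^{(k)})z')$, with the same proof.

Given variables $Y_k=f_k(a_kz_k)$, we have $Y_k-\E Y_k=\sum_m\Delta_{k+m}Y_k$. For each $m$, the sums $\sum_{k\le j}\Delta_{k+m}Y_k$ form a martingale in $j$. Let $S_m^*$ be its maximal modulus. By Doob's inequality and \eqref{mixingale},
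\begin{equation}\label{doob}
\max_j\Bigl|\sum_{k\le j}(Y_k-\E Y_k)\Bigr|\le\sum_{m\in\Z}S_m^*,\qquad\|S_m^*\|_2^2\ll e^{-2c|m|}\sum_k\|f_k\|_*^2 .
\end{equation}

From now on $f_k=E_k\circ a_{-k}$, so that $Y_k=E_k(z_k)$ and $\E Y_k=0$. With $A_k=a_k\Omega_k$, the functions $f_k$ and $f_k\circ g-f_k$ have the form $\tilde h-\int h$, with $h=\one_{A_k}$ and $h=\one_{g^{-1}A_k}-\one_{A_k}$ respectively. In both cases $|h|\le1$. By \eqref{tube},
\begin{equation}\label{hbound}
\|h\|_1\ll v_k,\qquad\text{respectively}\qquad\|h\|_1\ll v_k\dist(g,1).
\end{equation}

\smallskip
\noindent\underline{Case $d\ge2$.} By \eqref{rogers} and \eqref{hbound}, $\|f_k\|_*^2\ll v_k$. We conclude by \eqref{doob} and Chebyshev's inequality.

\smallskip
\noindent\underline{Case $d=1$.} Here $f_k$ need not be in $L^2$. Put
\[\Lambda=\log W,\qquad p=W/M^2\in[\Lambda^{-2},(\Lambda\log\Lambda)^{-1}],\qquad M'=Mp^{1/4}.\]
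Let $f_k'=\max(-M',\min(f_k,M'))$ and $Y_k'=f_k'(a_kz_k)$. By Lemma \ref{oneblock},
\begin{equation}\label{trunc}
\sum_k|\E Y_k'|\ll W/M'\le M,\qquad\|f_k'\|_4^4\ll M'^2v_k.
\end{equation}

\emph{Large values.} By \eqref{planar}, $|Y_k|\le H_k:=C_0\sqrt{v_k}/\sys(a_kz_k)$ for a constant $C_0$. Consider the integers $i\ge0$ with $2^i\le2p^{-1/4}$. The indicator of $G_{k,i}=\{H_k>2^{-i}M\}$ is at most $F(a_kz_k)$, where $F$ is a Lipschitz cutoff in $\log\sys$ with $m_X(F)+\|F\|_*^2\ll p_{k,i}:=4^iv_k/M^2$. Using \eqref{mix} if $z_k=z_{k'}$, and independence otherwise, we get
\[\PP(G_{k,i}\cap G_{k',i})\ll p_{k,i}p_{k',i}+e^{-c|k-k'|}\sqrt{p_{k,i}p_{k',i}}.\]
For a large constant $C_1$, the sum of these probabilities over $|k-k'|>C_1(i+1)$ is $O(16^ip^2+2^{-i}p)$. Summing over $i$ gives $O(p)$. Also $\PP(\bigcup_kG_{k,0})\ll p$. So, outside an event of probability $O(p)$, all $H_k$ are at most $M$, and for each $i$ only $O(i+1)$ of them exceed $2^{-i}M$. Then
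\[\sum_k|Y_k-Y_k'|\le\sum_kH_k\one_{H_k>M'}\ll M\sum_i(i+1)2^{-i}\ll M .\]

\emph{Norm of the truncation.} Let $h$ be as in \eqref{hbound}. We have $\tilde h=\tilde h_1^{\rm pr}+\tilde h_2^{\rm pr}$, where $h_1=\sum_{j\le W}h(j\,\cdot)$ and $h_2=\sum_{j>W}h(j\,\cdot)$. Moreover
\[\|h_1\|_2^2\le\sum_{j,j'\le W}\frac{\|h\|_1}{\max(j,j')^2}\ll\Lambda\|h\|_1,\qquad\|h_2\|_1\ll\|h\|_1/W .\]
Use $\min(|a+b|,2M')^2\le2a^2+4M'|b|$, with \eqref{rogers} for $h_1$ and Siegel's formula for $h_2$. As $M'\le W$, we find that $\min(|\tilde h-\int h|,2M')^2$ has mean $O(\Lambda\|h\|_1)$. Therefore $\|f_k'\|_*^2\ll\Lambda v_k$.

Apply \eqref{doob} to the $Y_k'$. Take $m_*=C_2\log\Lambda$ with $C_2$ large. The terms with $|m|>m_*$ have total $L^2$ norm $O(\sqrt W)$, so their sum exceeds $M$ with probability $O(p)$.

\emph{Conditional variances.} Fix $|m|\le m_*$. The predictable variation of the $m$-th martingale is $V_m=\sum_kZ_k$, where
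\[Z_k=\E_{i-1}\bigl[(\E_iY_k')^2\bigr]-(\E_{i-1}Y_k')^2,\qquad i=k+m.\]
By \eqref{mixingale}, $\E V_m\ll e^{-2c|m|}W\Lambda\le e^{-2c|m|}M^2/\log\Lambda$. By \eqref{trunc}, $\|Z_k\|_2\ll M'\sqrt{v_k}$.

For $i\ge0$ we have $\E_iY_k'=F(a_iu(w^{(i)})z')$, where $F$ is an average of functions $f_k'\circ a_{-m}u(y)$ with $y$ bounded. Thus $\|F^2\|_*\ll M'e^{|m|}\|f_k'\|_*\ll M'\sqrt{v_k}\,\Lambda^{O(1)}$. The same applies with $i-1$ in place of $i$, and negative indices give constants. By the variant of \eqref{mixingale} stated after it, for $n\ge1$,
\[\|\Delta_{k+m-n}Z_k\|_2\ll M'\sqrt{v_k}\,\min(1,\Lambda^{O(1)}e^{-cn}).\]
For fixed $n$, these variables are orthogonal as $k$ varies. Summing over $n$ gives
\[\|V_m-\E V_m\|_2\ll M'\sqrt W\log\Lambda=M^2p^{3/4}\log\Lambda.\]
So, outside an event of probability $O(p^{5/4}\log^3\Lambda)=O(p)$, we have for all $|m|\le m_*$
\[V_m\le b_m:=\E V_m+M^2p^{1/8}.\]

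\emph{Conclusion.} The martingale increments are bounded by $2M'$. Freedman's inequality \cite{Fr} therefore gives
\[\PP(S_m^*>x,\ V_m\le b_m)\le2\exp\Bigl(-\frac{x^2}{2(b_m+2M'x)}\Bigr).\]
Take $x=C_3M/(1+m^2)$ with $C_3$ large. Since $p\le1/\Lambda$ and $|m|\ll\log\Lambda$, the right side is $O(\Lambda^{-3})$. Its sum over $|m|\le m_*$ is $O(p)$. So $\sum_mS_m^*\ll M$ outside an event of probability $O(p)$. Together with \eqref{trunc} and the bound for large values, this proves the proposition.
\end{proof}

\subsection{Conclusion}
\begin{proof}[Proof of Theorems \ref{main} and \ref{test}(i)]
By Proposition \ref{disint} we may work with a Moran measure. Take $c\le1$ from Theorem \ref{coupling}, and define big and small blocks with $\gamma=c/(3d+6)$.

By Proposition \ref{big} and \eqref{sumv}, the big blocks contribute to \eqref{split} at most
\[O\Bigl(\Psi(n)^{1/2}\sum_je^{-\beta\gamma j}\Bigr)=O(\Psi(n)^{1/2}).\]
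This is acceptable, because $x\Phi(x)^{-2}\le\int_0^\infty\Phi^{-2}$.

In each small block, mark $O(1+v_k)$ integers, including $\max I_k$, so that $\Psi$ increases by $O(1)$ from $q_k-1$ to the first mark and from each mark to the next. This is possible since $\psi$ is bounded. By monotonicity, $E_k^*\le\max_{n\text{ marked}}|E_{k,n}|+O(1)$.

Let $T_j=(1+\gamma)^j$, and choose an integer $j_0$ with $T_{j_0}\ge4$. Fix a residue class modulo $j_0$. Let $\mathcal S$ be the set of small $k$ that lie in a window $[T_j,T_{j+1})$ with $j$ in this class. It suffices to bound the contribution of $\mathcal S$ to \eqref{split}. Theorem \ref{coupling}, applied to these times $T_j$, gives independent Haar lattices $z_j'$. For $k\in\mathcal S\cap[T_j,T_{j+1})$, put $z_k=a_{-T_j}z_j'$. We claim that almost surely
\begin{equation}\label{same}
E_{k,n}(y_0)=E_{k,n}(z_k)\quad\text{for all large }k\in\mathcal S\text{ and all marked }n\in I_k.
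\end{equation}
Indeed, $a_{T_j}\Omega_{k,n}=RA$, where $R=e^{3\gamma T_j}$ and $A$ is a bounded tube. Suppose $\dist(y_{T_j},z_j')\le e^{-cT_j}$. Then the two lattices have equally many points in $RA$, unless $z_j'$ has a non-zero point in $R(A^+\smallsetminus A^-)$, where $h\asymp e^{-cT_j}$. By Siegel's formula and \eqref{tube}, this has probability $O(R^{d+1}e^{-cT_j})$. The window contains $O(T_je^{2\gamma T_j})$ marks, so the total probability is $O(T_je^{-\gamma T_j})$. Borel--Cantelli proves \eqref{same}.

Suppose that $\sum\psi(q)^d<\infty$. By \eqref{sumv} there are finitely many big blocks, and $\sum_{k\in\mathcal S}|z_k\cap\Omega_k|$ has finite mean. By \eqref{same}, $N(s,n)$ is almost surely bounded. This settles the convergent case of both theorems.

Suppose that the series diverges. For large $i$, let $\mathcal K_i=\{k\in\mathcal S:\Psi(q_k)\le2^{i+1}\}$. By \eqref{sumv}, $\sum_{k\in\mathcal K_i}v_k\le W_i:=C2^i$ for a constant $C$. Put
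\[M_i=\min\bigl(C'\Phi(2^i),\sqrt{W_i}\log W_i\bigr),\]
where $C'$ is large enough for Proposition \ref{maximal} to apply when $d=1$. As $\Phi$ is monotone and $\int\Phi^{-2}<\infty$, we have $\sum_iW_i/M_i^2<\infty$. By Lemma \ref{oneblock}, Proposition \ref{maximal} and Borel--Cantelli, almost surely, for large $i$,
\[
\max_{k\in\mathcal K_i}E_k^*(z_k)+\max_j\Bigl|\sum_{k\in\mathcal K_i,\,k\le j}E_k(z_k)\Bigr|\ll\Phi(2^i).
\]
Taking $i$ with $2^i\le\Psi(n)<2^{i+1}$ and using \eqref{same}, we obtain Theorem \ref{test}(i). The divergent case of Theorem \ref{main} follows on choosing $\Phi(x)=x^{1/2}(\log x)^{1/2+\eps}$ for large $x$.
\end{proof}

\section{Optimality}\label{s-opt}

\begin{proof}[Proof of Theorem \ref{test}(ii)]
We have $\sum_i2^i\Phi(2^{i+1})^{-2}=\infty$. Choose $U_i\ge1$ with $U_i/\Phi(2^{i+1})\to\infty$ and $\sum_i2^i/U_i^2=\infty$. Form a sequence $(V_j)$ by listing each $U_i$ in turn $\lfloor2^i/U_i\rfloor$ times. The indices with $U_i>2^i$ contribute a finite amount to the last series, so
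\[\sum_jV_j^{-1}=\infty,\qquad V_j/\Phi(V_1+\dots+V_j)\to\infty.\]
Given integers $0=Q_0<Q_1<\cdots$, define $\delta_j$ by $Q_j(2\delta_j)^d=V_j$, and put $t_j=\log(Q_j/\delta_j)$. Choose the $Q_j$ to grow so fast that $t_1\ge1$ and, for $j\ge2$,
\[Q_j\ge2Q_{j-1},\qquad\delta_j\le\min(\delta_{j-1},e^{-Q_{j-1}}),\qquad t_j\ge4t_{j-1}.\]
Set $\psi=\delta_j$ on $(Q_{j-1},Q_j]$. Then $\Psi(Q_j)-\Psi(Q_{j-1})\in[V_j/2,V_j]$. The map $a_{t_j}$ sends the box $\{\|y\|_\infty<\delta_j,\ |z|\le Q_j\}$ to a cube of half-side $R_j\asymp V_j^{1/(d+1)}$.

By Proposition \ref{disint} we may again work with a Moran measure. Take $z_j$ from Theorem \ref{coupling}, and let $\eps>0$ be a small constant. By \eqref{geom}, the independent events $\{\sys(z_j^*)\le\eps/R_j\}$ have probability $\asymp\eps^{d+1}/V_j$. So almost surely infinitely many occur.

For such a large $j$, we have $\sys(y_{t_j}^*)\le2\eps/R_j$. Thus $y_{t_j}$ has a sublattice of rank $d$ and covolume at most $2\eps/R_j$. By van der Corput's form of Minkowski's theorem, it has at least $c_dV_j/\eps$ points in the open ball of radius $R_j$, where $c_d>0$ depends only on $d$. If $\eps$ is small enough, this gives at least $3V_j$ pairs $(p,q)$ with $1\le q\le Q_j$ and $\|qs-p\|_\infty<\delta_j$.

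By Corollary \ref{dioph}(ii), $\|qs-p\|_\infty\gg q^{-2}$, so all these pairs have $q>Q_{j-1}$ when $j$ is large. Hence $N-\Psi$ increases by at least $2V_j$ between $Q_{j-1}$ and $Q_j$. At one of these two points, $|N-\Psi|\ge V_j$, while $\Psi\le V_1+\dots+V_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
Choose integers $1=l_0<l_1<\cdots$ and put $\pi_j=2^{j^2}/l_j$ for $j\ge1$. If the $l_j$ grow fast enough, then
\[\sum_{j\ge1}\pi_j<1,\qquad\sum_{i>j}\pi_i\le2^{-j}\pi_j,\qquad\sum_{j\ge1}\pi_j\,\omega(l_j\log3)<\infty.\]
Put $\pi_0=1-\sum_{j\ge1}\pi_j$. Let $\lambda$ be the law of $x\mapsto3^{-L}(x+e)$, where $\PP(L=l_j)=\pi_j$ and $e$ is independent of $L$ and uniform in $\{1,2\}^d$. The fixed points $e/2$ of the maps with $L=1$ span $\R^d$ affinely, so $\lambda$ is irreducible. Its stationary measure is the law of
\[s=\sum_{n\ge1}3^{-S_n}e_n\in[0,1]^d,\qquad S_n=L_1+\dots+L_n,\]
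where the $(L_n,e_n)$ are independent copies of $(L,e)$.

Let $n_j$ be the first $n$ with $L_n\ge l_j$. Then $\PP(L_{n_j}\ne l_j)\le2^{-j}$, and
\[\E S_{n_j-1}\le\pi_j^{-1}\sum_{i<j}\pi_il_i\ll4^{-j}l_j.\]
So almost surely, for large $j$, we have $L_{n_j}=l_j$ and $0<S_{n_j-1}\le l_j/j$. Put $q_j=3^{S_{n_j-1}}$ and $p_j=q_j\sum_{n<n_j}3^{-S_n}e_n\in\Z^d$. The coordinates of $p_j$ are prime to $3$, and
\[q_j\le3^{l_j/j},\qquad3^{-l_j}\le\|q_js-p_j\|_\infty\le3^{1-l_j}.\]
As $q_j\to\infty$, this shows that $s\in W(q\mapsto q^{-2})$.

Now let $d=1$. Put $Q_j=3^{l_j-2}$, and $\psi=3^{-l_j}$ on $(Q_{j-1},Q_j]$ for $j\ge1$. Then $\sum\psi(q)=\infty$. Suppose that $j$ is large, $q\in(Q_{j-1},Q_j]$ and $|qs-p|<3^{-l_j}$. Then
\[|qp_j-q_jp|\le q|q_js-p_j|+q_j|qs-p|\le\tfrac13+3^{l_j/j-l_j}<1 .\]
So $(p,q)$ is a non-zero integer multiple of the primitive vector $(p_j,q_j)$. This forces $|qs-p|\ge3^{-l_j}$, a contradiction. Hence $s\notin W(\psi)$.
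\end{proof}

\end{document}
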